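# A numerical criterion for tameness, with applications to coverings and complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a tame algebra, the Auslander–Reiten translation changes the dimension of a $d$-dimensional indecomposable module by $O(\sqrt d)$. Over a wild algebra, it increases the dimension of arbitrarily large indecomposables by a fixed proportion. From this dichotomy we deduce that Galois coverings with arbitrary groups preserve tameness in both directions, provided the stabilizers of indecomposables have invertible order. We obtain the same conclusion for two classes of non-Galois coverings. We also prove that every module over a tame self-injective algebra has complexity at most two, with no finiteness assumption on cohomology.

## 1. Introduction

Throughout, $k$ is an algebraically closed field, "tame" includes finite representation type, and $\tau=D\operatorname{Tr}$ is the Auslander–Reiten translation.

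De la Peña and Redondo [PR] introduced balanced covering functors, a class containing all Galois coverings. They proved that if $F:A\to B$ is balanced and $B$ is tame, then $A$ is tame. To use a covering to prove that an algebra is tame, one needs the converse. The difficulty is that $B$-modules need not come from finite-dimensional $A$-modules. We overcome it with a characterization of tameness that can be tested on a covering.

**Theorem A.** *Let $B$ be a basic finite-dimensional algebra.*

1. *If $B$ is tame, every finite-dimensional indecomposable module $X$ satisfies*
$$\bigl|\sqrt{\dim\tau X}-\sqrt{\dim X}\bigr|\le 2\sqrt{\dim B}.$$
2. *If $B$ is wild, there is $c>0$ such that, for infinitely many $d$, the indecomposable modules $X$ with*
$$\dim X=d,\qquad \dim\tau X\ge(1+c)d$$
*depend on at least $cd^2$ parameters.*

*In particular, $B$ is tame if and only if $\dim\tau X/\dim X\to1$ as $\dim X\to\infty$ over the indecomposable modules.*

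Call two objects $a,a'$ of a locally bounded category $A$ *adjacent* if $A(a,a')\ne0$ or $A(a',a)\ne0$. For a set $\Theta$ of objects, let $\partial\Theta$ consist of its members adjacent to an object outside $\Theta$. Call $A$ *amenable* if $\inf|\partial\Theta|/|\Theta|=0$, the infimum being over finite nonempty $\Theta$.

**Theorem B.** *Let $F:A\to B$ be a covering functor of locally bounded categories. In each of the following cases, $A$ is tame if and only if $B$ is tame.*

- **(a)** *$F$ is Galois with group $G$, and the stabilizer $G_X=\{g:gX\cong X\}$ of every finite-dimensional indecomposable $A$-module has order invertible in $k$.*
- **(b)** *$\operatorname{char}k=0$, $A$ is connected, $B$ is finite-dimensional, and $F$ is induced by a covering of quivers with relations.*
- **(c)** *$\operatorname{char}k=0$, $A$ is amenable, $B$ is connected and finite-dimensional, and $F$ is balanced.*

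The stabilizers in (a) are finite, so (a) applies to every Galois covering in characteristic zero. The condition on their orders cannot be omitted, by an example of Geiss and de la Peña in characteristic two [GP]. In Section 7 we show that "balanced" cannot be omitted from (c), even for double coverings.

**Theorem C.** *Every finite-dimensional module over a tame self-injective algebra has complexity at most two. That is, the dimensions of the terms of its minimal projective resolution grow at most linearly.*

### Previous results and what is new

*The translation.* Crawley-Boevey [CB] proved that, over a tame algebra, $\tau$ fixes all but finitely many indecomposables of each dimension. This gives no bound for the remaining modules, whereas Theorem A(1) applies to all of them. The converse of his theorem was stated by Zhang and Xu [ZX] and recently given a shorter proof by Chen, Chen, Wen and Xia [CCWX]: a wild algebra has infinitely many indecomposables of one dimension with $\tau X\not\cong X$. Theorem A(2) strengthens non-isomorphism to a linear gap in dimension, by an independent argument.

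*Coverings.* Dowbor and Skowroński [DS1] treated locally support-finite Galois coverings with trivial stabilizers. The case of torsion-free groups is the main theorem of a preprint of Drozd and Ovsienko [DO], which uses reduction of boxes. Drozd [D2] announced an extension to groups without elements of order $\operatorname{char}k$; I know of no written proof. Theorem B(a) contains these statements on tameness and restricts only the stabilizers. Parts (b) and (c) are converses to the theorem of [PR]. For coverings of finite degree, (c) also follows from a standard transfer argument.

*Complexity.* Theorem C was stated by Rickard [R] in 1990, but his proof has a gap; see [FW]. It has been recovered for finite group schemes [Fa], and under finite generation hypotheses on cohomology [BS, FW, BEPW]. We need no such hypothesis.

Both parts of Theorem A are proved by counting modules together with an endomorphism, a device that goes back to Kac [K].

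## 2. Conventions and parameter counts

Modules over a locally bounded category $A$ are covariant linear functors to vector spaces. A module $X$ is *finite* if $\dim X=\sum_a\dim X(a)$ is finite, and *locally finite* if each $X(a)$ is finite-dimensional. We write $P_a=A(a,-)$, and $S_a$ for its simple top. The symbols $\hom$, $\operatorname{end}$ and $\operatorname{ext}$ denote dimensions. A basic finite-dimensional algebra is regarded as a locally bounded category with finitely many objects.

For a set $\Sigma$ of objects, the modules supported on $\Sigma$ are the modules over the quotient $A_\Sigma$ of $A$ by the other objects. The category $A$ is tame if and only if the algebra $A_\Sigma$ is tame for every finite $\Sigma$. By Drozd's theorem [D1, CB], a finite-dimensional algebra that is not tame is wild.

Let an algebraic group act on a variety, and let $Z$ be a stable constructible subset. Let $Z_j$ be the union of the $j$-dimensional orbits in $Z$. The *number of parameters* of $Z$ is
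$$\operatorname{par}Z=\max_j(\dim Z_j-j).$$
All sets whose dimensions we compute are defined by first-order conditions on matrices of bounded size. They are therefore constructible by Chevalley's theorem. This applies, for example, to the relation $N\cong\tau M$ between modules of fixed dimensions.

**Lemma 1.** *Let $\varphi$ be a map from the orbits in $Z$ to the orbits in $Z'$ whose graph, as a subset of $Z\times Z'$, is constructible. If $\varphi$ is injective, then $\operatorname{par}Z\le\operatorname{par}Z'$. If it is surjective, then $\operatorname{par}Z\ge\operatorname{par}Z'$.*

*Proof.* Let $R$ be the part of the graph in $Z_j\times Z'_l$, with projections $Y$ and $Y'$. If $R$ is nonempty, then
$$\dim Y+l=\dim R\ge\dim Y'+j,$$
with equality when $\varphi$ is injective. The sets $Y$ cover $Z$, and the sets $Y'$ cover $Z'$ when $\varphi$ is surjective. ∎

For a finite-dimensional algebra $B$, let $\operatorname{Rep}_B(d)$ be the variety of module structures on $k^d$, with its $\mathrm{GL}_d$-action. Let $\mu(d)$ be its number of parameters, and $p(d)$ that of the subset of indecomposables. Lemma 1 gives
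$$\mu(d)\le\max_{d_1+\dots+d_s=d}\ \sum_i p(d_i).\tag{1}$$
It also gives the following standard estimates (compare [P, Ge]).

- If $B$ is tame, then $p(d)\le1$, so $\mu(d)\le d$.
- If $B$ is wild, then $\limsup p(d)/d^2>0$. Indeed, a representation embedding of $k\langle x,y\rangle$-modules, given by a bimodule of rank $\rho$, yields $p(\rho n)\ge n^2+1$.

The orbit of $M$ has dimension $d^2-\operatorname{end}M$. Hence, for stable constructible $Z\subseteq\operatorname{Rep}_B(d)$,
$$\dim\{(M,t):M\in Z,\ t\in\operatorname{End}M\}=d^2+\operatorname{par}Z.\tag{2}$$

## 3. Wild algebras

Let $B$ be basic of dimension $b$, and put $\Lambda=B[T]$. A $\Lambda$-module is a pair $(M,t)$ with $t\in\operatorname{End}_BM$. For a stable constructible set $\mathcal Z$ of $d$-dimensional pairs, put
$$\|\mathcal Z\|=\dim\mathcal Z-d^2.$$
By (2), $\|\mathcal Z\|\le\mu(d)$.

Regard each simple $B$-module $S$ as a one-dimensional $\Lambda$-module with $T=0$. Define
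$$h_S(M,t)=\dim\ker\bigl(t\mid\operatorname{Hom}_B(S,M)\bigr),\qquad e_S(M,t)=\dim\ker\bigl(t\mid\operatorname{Ext}^1_B(M,S)\bigr).$$
Then $h_S(M,t)=\hom_\Lambda(S,M)$. Applying $\operatorname{Hom}_\Lambda(-,S)$ to the exact sequence
$$0\to M[T]\xrightarrow{\,T-t\,}M[T]\to M\to0$$
gives
$$e_S(M,t)=\operatorname{ext}^1_\Lambda(M,S)-\hom_\Lambda(M,S).\tag{3}$$

**Lemma 2.** *Suppose that $t$ is nilpotent for all $(M,t)\in\mathcal Z$, and that all the functions $h_S,e_S$ are constant on $\mathcal Z$. Then*
$$\|\mathcal Z\|\le b^2d\sum_Sh_S,\tag{4}$$
*and, for every $S$ and every integer $0\le r\le h_S$,*
$$\|\mathcal Z\|\le\mu(d-r)+r(e_S-h_S)+r^2.\tag{5}$$

*Proof.* Put $h=\sum_Sh_S$. The $B$-module $\ker t$ has socle of dimension $h$, so its dimension is at most $bh$. Thus $t$ has at most $bh$ Jordan blocks, and its centralizer in $\operatorname{End}_k(k^d)$ has dimension at most $bhd$. The $B$-module structure is determined by $b$ elements of this centralizer. Since $t$ varies in a space of dimension $d^2$, we obtain (4).

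For (5), consider the triples $(M,t,U)$ with $(M,t)\in\mathcal Z$ and $U\cong S^r$ a $\Lambda$-submodule. They form a set of dimension $\dim\mathcal Z+r(h_S-r)$.

We bound this dimension by choosing the data in another order.

- The subspace $U$ varies in a Grassmannian of dimension $r(d-r)$. Its module structure is then determined.
- The $\Lambda$-module structure on $N=k^d/U$ varies in a set of dimension at most $(d-r)^2+\mu(d-r)$.
- The remaining off-diagonal block is a derivation $\Lambda\to\operatorname{Hom}_k(N,U)$. By (3), such derivations form a space of dimension $r(d-r)+r\,e_S(N)$.

The long exact sequence for $0\to S^r\to M\to N\to0$, together with (3), gives $e_S(N)\le e_S+r$. Hence
$$d^2+\|\mathcal Z\|+rh_S-r^2\le 2r(d-r)+(d-r)^2+\mu(d-r)+r(e_S+r),$$
which is (5). ∎

For an indecomposable module $M$, let $h_S(M)$ and $e_S(M)$ be the minima of $h_S(M,t)$ and $e_S(M,t)$ over $t\in\operatorname{rad}\operatorname{End}M$. All these minima are attained simultaneously on a dense open subset of $\operatorname{rad}\operatorname{End}M$. Call its elements *generic*.

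**Lemma 3.** *If $M$ is indecomposable and not projective, then $e_S(M)=h_S(\tau M)$.*

*Proof.* The Auslander–Reiten formula [ARS] is an isomorphism
$$\operatorname{Ext}^1_B(M,S)\cong D\overline{\operatorname{Hom}}_B(S,\tau M),$$
compatible with the algebra isomorphism $\underline{\operatorname{End}}\,M\cong\overline{\operatorname{End}}\,\tau M$.

A nonzero map $S\to\tau M$ factoring through an injective would extend to an embedding of the injective hull of $S$. This is impossible, since $\tau M$ is indecomposable and not injective. Thus $\overline{\operatorname{Hom}}(S,\tau M)=\operatorname{Hom}(S,\tau M)$.

It follows that the operators induced by $\operatorname{rad}\operatorname{End}M$ on $\operatorname{Ext}^1(M,S)$ are exactly the transposes of those induced by $\operatorname{rad}\operatorname{End}\tau M$ on $\operatorname{Hom}(S,\tau M)$. An operator and its transpose have the same nullity. ∎

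The idea of the next proof is that $\tau$ must increase $h_S$ substantially on a family with nearly the largest possible number of parameters. If $\tau$ also preserved dimensions approximately, this could be repeated indefinitely.

**Proof of Theorem A(2).** Put $\gamma=\limsup p(d)/d^2$, so that $0<\gamma\le b$. For each $\gamma'>\gamma$ there is $C\ge0$ with $p(d)\le\gamma'd^2+C$ for all $d$. By (1), $\mu(d)\le\gamma'd^2+Cd$. Therefore
$$\mu(d)\le(\gamma+o(1))d^2.\tag{6}$$

Call a sequence of stable constructible sets $Z_n\subseteq\operatorname{Rep}_B(d_n)$ of non-projective indecomposables *extremal* if:

- $d_n\to\infty$ and $\operatorname{par}Z_n/d_n^2\to\gamma$;
- on each $Z_n$, the functions $h_S(M)$, $e_S(M)$ and $\dim\tau M$ are constant.

The second condition can always be arranged without changing $\operatorname{par}Z_n$, by choosing one piece of a finite partition. In particular, extremal sequences exist.

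Let $\mathcal Z_n$ be the set of pairs $(M,t)$ with $M\in Z_n$ and $t$ generic. Since the radical of $\operatorname{End}M$ is a hyperplane, $\|\mathcal Z_n\|=\operatorname{par}Z_n-1$.

Let $\alpha$ be the supremum of $\limsup h_S(Z_n)/d_n$ over all simple modules $S$ and all extremal sequences. Clearly $\alpha\le1$, and (4) shows that $\alpha>0$. Choose $S$ and an extremal sequence with
$$h_S(Z_n)/d_n\longrightarrow\eta>\max(0,\alpha-\gamma).$$
For $0<\varepsilon<\eta$, apply (5) to $\mathcal Z_n$ with $r=\lfloor\varepsilon d_n\rfloor$. Dividing by $d_n^2$ and using (6), we get
$$\gamma\le\gamma(1-\varepsilon)^2+\varepsilon\Bigl(\liminf\frac{e_S(Z_n)}{d_n}-\eta\Bigr)+\varepsilon^2.$$
Letting $\varepsilon\to0$ gives
$$\liminf e_S(Z_n)/d_n\ge\eta+2\gamma>\alpha.\tag{7}$$

Let $d_n'$ be the value of $\dim\tau M$ on $Z_n$, and suppose that $\limsup d_n'/d_n\le1$. By Lemma 1, the set $\tau Z_n\subseteq\operatorname{Rep}_B(d'_n)$ has the same number of parameters as $Z_n$. Hence $d'_n\to\infty$, and (6) forces $d'_n/d_n\to1$.

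After passing to suitable pieces, $(\tau Z_n)$ is therefore extremal. By Lemma 3 and (7),
$$\liminf h_S(\tau Z_n)/d_n'>\alpha,$$
contradicting the definition of $\alpha$.

Thus $\limsup d_n'/d_n>1$. A subsequence of $(Z_n)$ proves the assertion, for any sufficiently small $c>0$. ∎

## 4. Tame algebras

**Proposition 4.** *Let $A$ be a tame locally bounded category, $X$ a finite indecomposable module, and $\Omega$ a finite set of objects. For $a\in\Omega$, choose an integer $L_a\ge0$ such that $(\operatorname{rad}\operatorname{End}\tau X)^{L_a}$ annihilates $(\tau X)(a)$. Then, for every real $x>0$,*
$$x\sum_{a\in\Omega}\bigl(\dim(\tau X)(a)-\dim X(a)\bigr)\le1+x^2\sum_{a\in\Omega}L_a\dim P_a.\tag{8}$$
*One may always take $L_a=\dim(\tau X)(a)$.*

For a preinjective Kronecker module, with both objects in $\Omega$ and $L_a=1$, this reads $4x\le1+4x^2$. So (8) is sharp.

*Proof.* The last assertion holds because the radical is nilpotent. All sums below are over $a\in\Omega$.

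Let $w:R_1\to R_0$ be a minimal projective presentation of $X$. Its endomorphism algebra
$$E=\{(t_1,t_0):t_0w=wt_1\}$$
is local. Write $J$ for its radical. The right $E$-module
$$V_a=\operatorname{coker}\bigl(\operatorname{Hom}(R_0,P_a)\to\operatorname{Hom}(R_1,P_a)\bigr)$$
is dual to $(\tau X)(a)$. The ideal $J$ acts on $\tau X$ by radical endomorphisms, so $V_aJ^{L_a}=0$.

Let $m$ be a large integer, and put
$$r=\lfloor xm\rfloor,\qquad Q=\bigoplus_aP_a\otimes_k\bigl(k[T]/T^{L_a}\bigr)^r,\qquad C_1=R_1^m,\qquad C_0=R_0^m\oplus Q.$$
Let $s\in\operatorname{End}Q$ be multiplication by $T$, and put $\kappa=\operatorname{end}C_1+\operatorname{end}C_0$.

*Step 1: the bound given by tameness.* Let $\mathcal C$ be the variety of pairs $(z,t)$, where $z:C_1\to C_0$ and $t=(t_1,t_0)$ is an endomorphism of $z$. As in (2),
$$\dim\mathcal C=\kappa+\operatorname{par}\operatorname{Hom}(C_1,C_0),$$
for the action of $\operatorname{Aut}C_1\times\operatorname{Aut}C_0$.

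The orbit of $z$ is determined by $\operatorname{coker}z$. Indeed, $z$ is the direct sum of a minimal presentation of its cokernel, an isomorphism of projectives, and a map from a projective to zero. The last two summands are determined by Krull–Schmidt.

These cokernels have dimension $O(m)$, and their supports lie in a finite set independent of $m$. Tameness and Lemma 1 therefore give
$$\dim\mathcal C\le\kappa+O(m).$$

*Step 2: an incidence set and an upper bound.* For an integer $q$, let $\mathcal T_q$ consist of the triples $(z,t,\iota)$ with $(z,t)\in\mathcal C$ and $\iota:Q\to C_0$ a split monomorphism, such that:

1. $t_0\iota-\iota s$ has image in $\operatorname{im}z$;
2. $C_0/(\operatorname{im}z+\operatorname{im}\iota)\cong X^m$;
3. $\hom(Q,\operatorname{im}z)=q$.

Fix a pair $(z,t)$ occurring in $\mathcal T_q$. Put $Y=\operatorname{coker}z$, with $T$ acting through $t_0$. By condition 1, the map $Q\to Y$ induced by $\iota$ commutes with $T$. Such a map is determined by $r$ elements of $Y(a)$ for each $a\in\Omega$. By condition 2,
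$$\sum_a\dim Y(a)\le m\sum_a\dim X(a)+\dim Q.$$
The maps $Q\to C_0$ inducing zero in $Y$ form a space of dimension $q$. Consequently
$$\dim\mathcal T_q\le\kappa+q+rm\sum_a\dim X(a)+r\dim Q+O(m),\tag{9}$$
uniformly in $q$.

*Step 3: a lower bound.* First let $\iota$ be the standard inclusion of $Q$. Consider the pairs $(z,t)\in\mathcal C$ of the form
$$z=\begin{pmatrix}\bar z\\u\end{pmatrix},\qquad t_0=\begin{pmatrix}\bar t_0&0\\v&s\end{pmatrix},$$
where $\bar z:R_1^m\to R_0^m$ lies in the orbit of $w^{\oplus m}$ and $(t_1,\bar t_0)\in\operatorname{rad}\operatorname{End}\bar z$. They satisfy conditions 1 and 2.

Since $\operatorname{End}\bar z\cong M_m(E)$ has radical of codimension $m^2$, the choices of $(\bar z,t_1,\bar t_0)$ form a set of dimension
$$\operatorname{end}C_1+\operatorname{end}R_0^m-m^2.$$
The remaining equation is linear in $(u,v)$:
$$ut_1-su=v\bar z.\tag{10}$$
Let $V$ be the cokernel of the map $\operatorname{Hom}(R_0^m,Q)\to\operatorname{Hom}(C_1,Q)$ induced by $\bar z$, and let $\psi$ be the operator on $V$ induced by $u\mapsto ut_1-su$. Equation (10) is solvable for $v$ exactly when the class of $u$ lies in $\ker\psi$. By rank–nullity, its solution space has dimension
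$$\hom(R_0^m,Q)+\dim\ker\psi.$$

We have
$$V\cong\bigoplus_a\bigl(V_a^m\otimes_k k[T]/T^{L_a}\bigr)^r,$$
with $\psi$ acting as $t_1-T$. Its cokernel on $V_a^m\otimes k[T]/T^{L_a}$ is $V_a^m/V_a^mt_1^{L_a}$. This equals $V_a^m$, because $V_aJ^{L_a}=0$. Hence $\dim\ker\psi=rm\sum_a\dim V_a$.

The pairs under consideration thus form a set of dimension
$$\Delta=\kappa-\hom(Q,C_0)-m^2+rm\sum_a\dim V_a.$$
Choose $q$ so that those satisfying condition 3 still form a set of dimension $\Delta$.

Now vary $t$ by a homotopy. Extend $h\in\operatorname{Hom}(Q,C_1)$ by zero on $R_0^m$, and put
$$t'=(t_1+hz,\ t_0+zh).$$
Then $t'_0\iota-\iota s=zh\iota$, so $(z,t',\iota)\in\mathcal T_q$. The pair $(z,t')$ determines $h$ up to an element of $\operatorname{Hom}(Q,\ker z)$, and then $h$ determines $t$. The pairs $(z,t')$ therefore form a set of dimension at least
$$\Delta+\hom(Q,C_1)-\hom(Q,\ker z)=\Delta+q.$$

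Finally, $\operatorname{Aut}C_0$ acts on $\mathcal T_q$. It acts transitively on the split monomorphisms $Q\to C_0$, which form a nonempty open subset of $\operatorname{Hom}(Q,C_0)$. Thus
$$\dim\mathcal T_q\ge\kappa+q-m^2+rm\sum_a\dim V_a.\tag{11}$$

*Step 4: comparison.* Since $\dim Q=r\sum_aL_a\dim P_a$, inequalities (9) and (11) give
$$rm\sum_a\bigl(\dim V_a-\dim X(a)\bigr)\le m^2+r^2\sum_aL_a\dim P_a+O(m).$$
Divide by $m^2$ and let $m\to\infty$. ∎

**Proof of Theorem A(1).** More generally, let $A$ be tame and locally bounded, with $\dim P_a\le b$ for all $a$. In (8), take $\Omega=\operatorname{supp}\tau X$ and $L_a=\dim(\tau X)(a)$. We obtain
$$x(\dim\tau X-\dim X)\le1+bx^2\dim\tau X\qquad(x>0).$$
Optimizing in $x$ gives $\dim\tau X-\dim X\le2\sqrt{b\dim\tau X}$, and hence
$$\sqrt{\dim\tau X}-\sqrt{\dim X}\le2\sqrt b.\tag{12}$$

Take $A=B$ and $b=\dim B$. If $X$ is not projective, the opposite inequality follows by applying (12) to the $B^{\mathrm{op}}$-module $\operatorname{Tr}X$, whose translate is $DX$. If $X$ is projective, it follows from $\dim X\le b$. ∎

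**Proof of Theorem C.** We may assume that $B$ is basic, of dimension $b$, and that $X$ is indecomposable and not projective. Put $N=\tau^nX$.

Since $\tau$ is an autoequivalence of the stable category, $\ell=\dim\underline{\operatorname{End}}\,N$ is independent of $n$. Every element of $(\operatorname{rad}\operatorname{End}N)^\ell$ factors through a projective. Since $N$ has no projective summand, every such endomorphism has image in $\operatorname{rad}N$. It follows that
$$(\operatorname{rad}\operatorname{End}N)^{\ell b}=0.$$

We may therefore apply (8) to each $\tau^nX$, with all objects in $\Omega$ and $L_a=\ell b$. Optimizing in $x$ gives
$$\dim\tau^{n+1}X-\dim\tau^nX\le2b\sqrt\ell.$$
Thus $\dim\tau^nX=O(n)$.

Over a self-injective algebra, $\tau$ is the second syzygy functor composed with the Nakayama functor [ARS], and the latter preserves length. So the $2n$-th syzygy of $X$ has dimension $O(n)$. A projective cover of a module $Y$ has dimension at most $b\dim Y$, so the odd syzygies and all terms of the resolution also grow at most linearly. ∎

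## 5. Locally finite modules

The pull-up of a finite module along an infinite covering is only locally finite. We now extend (8) to such modules.

Every locally finite module is a direct sum of indecomposables with local endomorphism rings [DS2, BC]. By Azumaya's theorem, this decomposition is unique up to isomorphism, and every indecomposable direct summand is isomorphic to one of its terms.

For a locally finite $A$-module $X$, define
$$\theta_a(X)=\hom(X,P_a)+\sum_{a'}\dim P_a(a')\bigl(\operatorname{ext}^1(X,S_{a'})-\hom(X,S_{a'})\bigr),$$
$$\delta_a(X)=\theta_a(X)-\dim X(a).$$
If $X$ is finite, then $\theta_a(X)=\dim(\tau X)(a)$. To see this, use the exact sequence
$$0\to\operatorname{Hom}(X,P_a)\to\operatorname{Hom}(R_0,P_a)\to\operatorname{Hom}(R_1,P_a)\to V_a\to0.$$
The multiplicities of $P_{a'}$ in $R_0$ and $R_1$ are $\hom(X,S_{a'})$ and $\operatorname{ext}^1(X,S_{a'})$, respectively.

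For finite $Y$, the spaces $\operatorname{Hom}(X,Y)$ and $\operatorname{Ext}^1(X,Y)$ are computed by the terms of degree $n=0,1,2$ of the standard complex
$$\prod_{a_0,\dots,a_n}\operatorname{Hom}_k\bigl(A(a_{n-1},a_n)\otimes\dots\otimes A(a_0,a_1)\otimes X(a_0),\,Y(a_n)\bigr).$$
These terms involve only objects within distance two of $\operatorname{supp}Y$ in the adjacency graph. Hence $\theta_a(X)$ and $\delta_a(X)$ are finite, and depend only on the restriction of $X$ to the full subcategory of objects within distance three of $a$. In particular, they are additive over direct sum decompositions of a locally finite module.

The next lemma is a form of the approximation technique of Dowbor and Skowroński [DS2].

**Lemma 5.** *Let $X$ be locally finite and indecomposable, and let $\Sigma$ be a finite full subcategory with $X|_\Sigma\ne0$. There is a finite indecomposable $A$-module $X'$ with $X'|_\Sigma\cong X|_\Sigma$.*

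*Proof.* The ring $\operatorname{End}X$ is the inverse limit of the finite-dimensional algebras $\operatorname{End}(X|_\Theta)$, over finite $\Theta\supseteq\Sigma$. By the Mittag-Leffler property for finite-dimensional spaces, there is a $\Theta$ such that $\operatorname{End}(X|_\Theta)$ and $\operatorname{End}X$ have the same image in $\operatorname{End}(X|_\Sigma)$. This image is local.

Let $X''$ be the submodule generated by the spaces $X(a)$ with $a\in\Theta$. It is finite and agrees with $X$ on $\Theta$. Every idempotent endomorphism of $X''$ therefore restricts to $0$ or $1$ on $\Sigma$. So exactly one term in an indecomposable decomposition of $X''$ is nonzero on $\Sigma$. Take this term as $X'$. ∎

Applying Lemma 5 to the objects within distance three of $\Omega$, and then Proposition 4, gives the following.

**Corollary 6.** *Let $A$ be tame, with $\dim P_a\le b$ for all $a$. For every locally finite indecomposable $X$, every finite set $\Omega$ of objects and every $x>0$,*
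$$\sum_{a\in\Omega}\bigl(x\,\delta_a(X)-bx^2\,\theta_a(X)\bigr)\le1.\tag{13}$$

The essential point is that the right-hand side does not depend on $\Omega$.

## 6. Coverings

A *covering functor* $F:A\to B$ is a linear functor, surjective on objects, that induces bijections
$$\bigoplus_{Fa'=j}A(a,a')\to B(Fa,j),\qquad\bigoplus_{Fa=i}A(a,a')\to B(i,Fa').$$
Each bijection defines a projection $B(Fa,Fa')\to A(a,a')$. The covering is *balanced* if these two projections always agree.

We use the following facts from [BG, Ga, PR].

- The pull-up $F_\bullet M=MF$ is exact and preserves projectives. It has left and right adjoints given by
$$F_\lambda X(i)=\bigoplus_{Fa=i}X(a),\qquad F_\rho X(i)=\prod_{Fa=i}X(a).$$
Moreover, $F_\lambda P_a=P_{Fa}$.
- If $F$ is balanced and $X$ is finite, the module structures $F_\lambda X$ and $F_\rho X$ on these spaces coincide.
- Galois coverings, and coverings induced by coverings of quivers with relations, are balanced.
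- For a Galois covering with group $G$, we have $F_\bullet F_\lambda X\cong\bigoplus_{g\in G}gX$.
- If $F$ is balanced and $B$ is tame, then $A$ is tame [PR, Theorem 0.2(b)].

The last fact gives one implication of Theorem B. From now on, assume that $A$ is tame.

We may also assume that $B$ is finite-dimensional. This is a hypothesis in (b) and (c). In (a), replace $F$ by the Galois coverings $A_{F^{-1}\Sigma}\to B_\Sigma$ for finite $\Sigma$, which inherit the hypotheses. Put $b=\dim B$. Then $\dim P_a\le b$ for every object $a$ of $A$.

**Lemma 7.** *If $F$ is balanced and $M$ is a finite $B$-module, then*
$$\theta_a(F_\bullet M)=\theta_{Fa}(M),\qquad\delta_a(F_\bullet M)=\delta_{Fa}(M).$$

*Proof.* Pulling up a projective resolution of $M$ gives
$$\operatorname{Ext}^n_A(F_\bullet M,Y)\cong\operatorname{Ext}^n_B(M,F_\rho Y).$$
Substitute this in the definition of $\theta_a$, using $F_\rho S_{a'}=S_{Fa'}$, $F_\rho P_a=P_{Fa}$, and $\sum_{Fa'=j}\dim P_a(a')=\dim P_{Fa}(j)$. ∎

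**Lemma 8.** *Let $F$ be balanced, let $M$ be a finite indecomposable $B$-module, and let $X$ be a finite indecomposable summand of $N=F_\bullet M$. Assume either that $\operatorname{char}k=0$, or that $F$ is Galois and $|G_X|$ is invertible in $k$. Then $M$ is a summand of $F_\lambda X$.*

*Proof.* The projection $N\to X$ and the inclusion $X\to N$ give, by adjunction, an endomorphism
$$\sigma:M\to F_\rho X=F_\lambda X\to M.$$
Since $\operatorname{End}M$ is local, it suffices to show that $\sigma$ is not nilpotent.

Let $e=(e_a)$ be the corresponding idempotent endomorphism of $N$, with image $X$. Identifying $N(a)$ with $M(Fa)$, we have
$$\sigma_i=\sum_{Fa=i}e_a.$$
Thus $\sigma$ has trace $\dim X$. This settles the case of characteristic zero.

In the Galois case, $F_\bullet\sigma=\sum_{g\in G}e^g$, where $(e^g)_a=e_{g^{-1}a}$. Each $e^g$ is an idempotent endomorphism of $N$ with image $gX$. Only finitely many of them are nonzero on the support of $X$.

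Consider their action on the finite-dimensional space $\operatorname{Hom}(X,N)/\operatorname{rad}(X,N)$, where the radical consists of the maps that are not split monomorphisms. Here $e^g$ acts as an idempotent of rank one if $gX\cong X$, and as zero otherwise. So $F_\bullet\sigma$ has trace $|G_X|\ne0$ on this space, and $\sigma$ is not nilpotent. ∎

**Proof of Theorem B(a).** Let $M$ be a finite indecomposable $B$-module with $\dim\tau M>\dim M$, and put $N=F_\bullet M$. By Lemma 7 and additivity, there are an object $a$ and an indecomposable summand $X$ of $N$ with $\delta_a(X)>0$.

We claim that $X$ is finite. Suppose not. Since $B$ has finitely many objects, there is an object $a'$ with $(gX)(a')\ne0$ for infinitely many $g\in G$. Every $gX$ is a summand of $gN=N$, and only finitely many isomorphism classes of indecomposable summands of $N$ are nonzero at $a'$. Hence $G_X$ is infinite.

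The numbers $\delta_{ga}(X)$ and $\theta_{ga}(X)$ do not depend on $g\in G_X$. Apply (13) to a set of $n$ objects in the infinite orbit $G_Xa$. This gives
$$n\bigl(x\,\delta_a(X)-bx^2\theta_a(X)\bigr)\le1$$
for all $n$ and all $x>0$. The bracket is positive for small $x$, a contradiction. This proves the claim.

By Lemma 8, $M$ is a summand of $F_\lambda X$. So $N$ is a summand of $\bigoplus_ggX$. Since $N$ is $G$-invariant, all translates of $X$ occur in it with the same multiplicity $m$:
$$N\cong\bigoplus_{g\in G/G_X}(gX)^m.$$
Evaluate the dimension and the function $\theta$ at one object of each fibre, and sum over the fibres. By Lemma 7, with $\lambda=m/|G_X|$,
$$\dim M=\lambda\dim X,\qquad\dim\tau M=\lambda\dim\tau X.$$
We have $\lambda\le1$, because $M$ is a summand of $F_\lambda X$. Hence (12) gives
$$\sqrt{\dim\tau M}-\sqrt{\dim M}\le2\sqrt b.$$
This bound is trivial when $\dim\tau M\le\dim M$, so it holds for every finite indecomposable $B$-module. By Theorem A(2), $B$ is not wild. ∎

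**Proof of Theorem B(b).** The universal Galois covering $\tilde B\to B$ of the given presentation of $B$ factors through a covering $\tilde B\to A$, again induced by a covering of quivers with relations ([MP]; see [PR, §2.3]). The latter covering is balanced, so $\tilde B$ is tame. Now apply (a) to $\tilde B\to B$. ∎

**Proof of Theorem B(c).** Let $M$ be an indecomposable $B$-module of dimension $d$, and fix an object $i$ of $B$. For a finite set $\Theta$ of objects of $A$, let $\Omega$ consist of the objects over $i$ whose ball of radius three lies in $\Theta$.

The adjacency graph of $A$ has degree at most $2b$. Since $B$ is connected, every object of $A$ is within distance $b$ of an object over $i$. By amenability, we can choose a finite nonempty $\Theta$ such that:

- $d\,|\partial\Theta|\le|\Theta|$;
- at least half of the objects of $\Theta$ have their ball of radius $b+3$ inside $\Theta$.

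The second condition gives $|\Theta|\le K|\Omega|$, with $K$ depending only on $b$.

Decompose $N=F_\bullet M$ into indecomposables, and count the terms whose support meets $\Theta$. A term supported inside $\Theta$ has dimension at least $d$, by Lemma 8. Since $\dim N(a)\le d$ for every $a$, there are at most $|\Theta|$ such terms. Every other term meeting $\Theta$ also meets $\partial\Theta$, because its support is connected. There are at most $d\,|\partial\Theta|\le|\Theta|$ of these.

Terms not meeting $\Theta$ contribute nothing to $\theta_a$ or $\delta_a$ for $a\in\Omega$. Summing (13) over the other terms and using Lemma 7, we obtain
$$|\Omega|\bigl(x\,\delta_i(M)-bx^2\theta_i(M)\bigr)\le2|\Theta|\le2K|\Omega|.$$
Divide by $|\Omega|$, sum over the at most $b$ objects $i$, and optimize in $x$. The result is
$$\dim\tau M-\dim M\le2b\sqrt{2K\dim\tau M}.$$
By Theorem A(2), $B$ is not wild. ∎

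## 7. A tame double covering of a wild algebra

**Proposition 9.** *In every characteristic there is a covering functor $A\to B$ of degree two with $A$ tame and $B$ wild.*

*Proof.* Let $A$ have objects $0_i,1_j,2_l$, for $i,j,l\in\{0,1\}$, and arrows
$$u_{ji}:0_i\to1_j,\qquad v_{lj}:1_j\to2_l,$$
with relations $v_{l0}u_{0i}=v_{l1}u_{1i}$. This is the tame algebra of [GP] displayed in [PR, §1.3(a)].

Let $B$ have objects $0,1,2$, each with endomorphism ring $k$, and put
$$B(0,1)=B(1,2)=B(0,2)=k[\epsilon]/(\epsilon^2).$$
Composition is multiplication, and there are no other nonzero morphisms. Define $F$ by forgetting the subscripts of objects and setting
$$F(u_{ji})=1+(i+j)\epsilon,\qquad F(v_{lj})=1+(l-j)\epsilon.$$
The product $F(v_{lj})F(u_{ji})=1+(i+l)\epsilon$ is independent of $j$, so $F$ is a functor. In each of these three expressions, fixing one index and varying the other gives a basis of $k[\epsilon]/(\epsilon^2)$. Thus $F$ is a covering functor.

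To see that $B$ is wild, grade it by $\deg\epsilon=1$. The associated Galois $\mathbb Z$-covering has objects $(p,n)$, with arrows from $(p,n)$ to $(p+1,n)$ and to $(p+1,n+1)$. Consider the following dimension vector.

| | $n=-1$ | $n=0$ | $n=1$ | $n=2$ |
|---|---|---|---|---|
| $p=0$ | 0 | 4 | 4 | 0 |
| $p=1$ | 2 | 6 | 6 | 2 |
| $p=2$ | 1 | 4 | 4 | 0 |

The only relation on its support is commutativity of the square from $(0,0)$ to $(2,1)$. For $m$ times this vector, the arrows have $162m^2$ matrix entries, the relation imposes $16m^2$ homogeneous equations, and the base change group has dimension $145m^2$. So there are at least $m^2$ parameters, and this Galois covering is not tame. By [PR, Theorem 0.2(b)], neither is $B$. ∎

Two questions remain open here. I do not know whether amenability can be removed from Theorem B(c). I also do not know whether $|\dim\tau X-\dim X|$ is bounded on the indecomposables of every tame algebra.
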